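\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,latexsym}

\newtheorem{thm}{\indent Theorem}[section]
\newtheorem{lem}[thm]{\indent Lemma}
\newtheorem{prop}[thm]{\indent Proposition}
\newtheorem{cor}[thm]{\indent Corollary}
\newtheorem{rmk}{{\indent\bf Remark}}[section]
\newcommand{\bbr}{{\mathbb R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\bS}{\overline\Sigma}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}
\title[The affine Plateau problem for surfaces]{The affine Plateau problem for surfaces: smoothness up to the boundary and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We solve the affine Plateau problem of Chern and Calabi for surfaces in the class of immersions that are smooth up to the boundary. A compact locally strongly convex surface with boundary in $\bbr^3$ can be deformed into an affine maximal surface, keeping its boundary and its tangent planes along the boundary, if and only if its Gauss map covers no hemisphere. The solution is unique, and it is smooth and locally strongly convex up to the boundary. We deduce that every compact affine maximal surface, whether or not it is a graph, has strictly larger affine area than all other surfaces in its deformation class. The main step is a Bernstein theorem on a half-plane.

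\vskip 2pt\noindent{\bf 2020 AMS Classification:} Primary 53A15; Secondary 35J40, 35J96, 49Q10.

\section{Introduction}

The affine area of a locally strongly convex surface in $\bbr^3$ is $\int\kappa^{1/4}$, where $\kappa$ is the Gauss curvature. The graph of a function $u$ with $D^2u>0$ is critical for it exactly when
\be\label{eq}
U^{ij}w_{ij}=0,\qquad w=(\det D^2u)^{-3/4},
\ee
where $(U^{ij})$ is the cofactor matrix of $D^2u$. Critical surfaces are called \emph{affine maximal} because of two theorems of Calabi \cite{Ca}. A critical graph has larger affine area than any other convex graph with the same boundary values and boundary gradient. For a critical surface that is not a graph, the second variation is negative definite. Recently Sun-Xing-Xu \cite{SXX} carried both statements over to surfaces with the Calabi affine normalization. Results of this kind leave two questions open: whether given boundary data are spanned by a smooth critical surface at all, and whether a critical surface that is not a graph is more than a local maximum.

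These questions make up the \emph{affine Plateau problem}, raised by Chern \cite{Ch} and Calabi. Its companion, the affine Bernstein problem, was solved for surfaces by Trudinger-Wang \cite{TW1} and Li-Jia \cite{LJ}. The preprints \cite{O1,O2} extend the Bernstein theorem up to dimension nine and give an entire counterexample in dimension ten. On the Plateau problem, the closest earlier work is that of Trudinger-Wang \cite{TW2}. They relaxed the condition on the tangent planes to an inclusion of Gauss images, found a maximizer when the Gauss map covers no hemisphere, and proved that a maximizing surface is smooth in its interior. They obtained uniqueness for graphs, and left the behaviour at the boundary open, see \cite[\S9]{TW2}. Regularity up to the boundary is known for the second boundary value problem \cite{TW3,Le}, in which $w$ is prescribed in place of the tangent planes. In the Plateau problem no boundary values for $w$ are given, and the main difficulty is to bound $w$ from both sides.

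Let $M$ be a compact connected surface with nonempty boundary and let $X_0:M\to\bbr^3$ be a locally strongly convex immersion. Here and below, such immersions are $C^\infty$ and have $\kappa>0$ on all of $M$, \emph{including $\partial M$}. Let $\mathcal S(X_0)$ be the set of immersions that can be reached from $X_0$ through a smooth family of locally strongly convex immersions whose values and tangent planes along $\partial M$ stay fixed. We say that the Gauss map \emph{covers a hemisphere} if it maps some open subset of $M\setminus\partial M$ diffeomorphically onto an open hemisphere.

\begin{thm}\label{T1}
The class $\mathcal S(X_0)$ contains an affine maximal immersion if and only if the Gauss map of $X_0$ covers no hemisphere. This immersion is unique up to reparametrization, and it depends smoothly on the boundary data.
\end{thm}

There is no restriction on the topology of $M$, no convexity condition on the boundary, and the Gauss map may have many sheets. The next theorem extends Calabi's theorem on graphs to all surfaces.

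\begin{thm}\label{T2}
If $X_0:M\to\bbr^3$ is affine maximal, then its affine area is strictly larger than that of every member of $\mathcal S(X_0)$ which is not a reparametrization of $X_0$.
\end{thm}

For graphs, Theorem \ref{T1} gives global regularity for the first boundary value problem.

\begin{cor}\label{C1}
Let $\Omega\subset\bbr^2$ be a bounded smooth domain, and let $\varphi\in C^\infty(\overline\Omega)$ satisfy $D^2\varphi>0$ on $\overline\Omega$. Then \eqref{eq} has a unique solution $u\in C^\infty(\overline\Omega)$ with $D^2u>0$ on $\overline\Omega$ and $u=\varphi$, $Du=D\varphi$ on $\partial\Omega$.
\end{cor}

A classical solution is the maximizer of the relaxed problem, see \cite[\S1]{TW2}. Hence for $n=2$ the maximizer of \cite[Theorem B]{TW2} is smooth up to the boundary. The a priori estimate behind these results is reduced by rescaling to the following Bernstein theorem.

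\begin{thm}\label{T3}
Let $v$ be a smooth solution of \eqref{eq} with $D^2v>0$ on the closed half-plane $\{x_2\ge0\}$, such that $v=\frac12x_1^2$ and $v_2=0$ on $\{x_2=0\}$. If $v_2$ is unbounded, then $v$ is a quadratic polynomial.
\end{thm}

The last hypothesis is needed, as is shown by $v=\frac12x_1^2+\psi(x_2)$ with $\psi''=(1+x_2)^{-4/3}$ and $\psi(0)=\psi'(0)=0$. The proof uses the harmonic conormal map and Hardy spaces, so it is two-dimensional. We make no claim in higher dimensions.

Section 2 collects the formulas and the known results that we use. Section 3 contains an interior estimate and the proof of Theorem \ref{T3}. In section 4 we show that limits of solutions have neither segments nor corners, and in section 5 we obtain estimates up to the boundary. Theorems \ref{T1} and \ref{T2} and Corollary \ref{C1} are proved in section 6.

\section{Preliminaries}

\noindent\textbf{2.1. Graphs and the conormal map}
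\vskip0.05in

A \emph{solution} of \eqref{eq} is always smooth with $D^2u>0$. The equation is preserved by affine changes of $x$, by adding an affine function to $u$, and by multiplying $u$ by a positive constant. We write $(u^{ij})=(D^2u)^{-1}$ and
$$\ell_x(y)=u(x)+Du(x)\cdot(y-x).$$

Put $\rho=(\det D^2u)^{-1/4}$, so that $w=\rho^3$, and give the domain the conformal structure of the metric $u_{ij}dx_idx_j$. Its Hodge operator satisfies
$$\rho^2{*du_1}=dx_2,\qquad \rho^2{*du_2}=-dx_1,\qquad d{*d\rho}=\tfrac13U^{ij}w_{ij}\,dx_1\wedge dx_2.$$
Hence for a solution the functions $\nu_0=\rho$, $\nu_1=\rho u_1$, $\nu_2=\rho u_2$ are harmonic. Up to sign they are the components of the conormal $\kappa^{-1/4}N$, where $N$ is the unit normal. We also obtain Lelieuvre's formulas (see \cite{Ca2,LSZH})
\be\label{lel}
\begin{gathered}
dx_1=\nu_2{*d\nu_0}-\nu_0{*d\nu_2},\qquad dx_2=\nu_0{*d\nu_1}-\nu_1{*d\nu_0},\\
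du=\nu_2{*d\nu_1}-\nu_1{*d\nu_2}.
\end{gathered}
\ee
If $f_a$ are holomorphic functions with $\im f_a=\nu_a$, then
\be\label{hol}
\nu_a{*d\nu_b}-\nu_b{*d\nu_a}=\im(f_b\,df_a)-d(\re f_b\,\im f_a).
\ee

We denote by $\|\cdot\|_p$ the quasi-norm of the Hardy space $H^p$ of the unit disc. Functions in $H^p$, $p>0$, have finite radial limits almost everywhere.

\begin{lem}\label{hardy}
{\rm(i) (Kolmogorov, Smirnov; see \cite{Du})} If $F$ is holomorphic in the disc and $\im F\ge0$, then $\|F\|_p\le C_p|F(0)|$ for $0<p<1$.

{\rm(ii) (Calder\'on \cite{Cd}; see also \cite{AC})} If $f,g\in H^p$, $0<p<\infty$, then
$\|\int_0^zf\,dg\|_{p/2}\le C_p\|f\|_p\|g\|_p$.
\end{lem}

\noindent\textbf{2.2. Support functions}
\vskip0.05in

Let $\Sigma$ be the interior of $M$. Extend $X_0$ as a locally strongly convex immersion to a connected open surface $\tS\supset M=\bS$. Its Gauss map $N:\tS\to S^2$ is a local diffeomorphism, and we give $\tS$ the pulled back spherical metric. For a function $h$ put $r[h]=\nabla^2h+hI$. If $r[h]>0$, then $X_h=hN+dN(\nabla h)$ is a locally strongly convex immersion with Gauss map $N$ and affine area
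$$\mathcal A(h,\Sigma)=\int_\Sigma(\det r[h])^{3/4}.$$
For the outer normal, $X_0=X_{h_0}$ with $h_0=X_0\cdot N$.

Up to reparametrization, $\mathcal S(X_0)$ consists of the $X_h$ with
\be\label{class}
h\in C^\infty(\bS),\quad r[h]>0\ \text{ on }\bS,\quad h=h_0,\ \nabla h=\nabla h_0\ \text{ on }\partial\Sigma .
\ee
Indeed, the set \eqref{class} is convex. Conversely, if $N_\tau$ are the Gauss maps of an admissible family, the vector field $-(dN_\tau)^{-1}\partial_\tau N_\tau$ vanishes on $\partial M$, and its flow makes $N_\tau$ independent of $\tau$. We call $h$ a \emph{solution for $(\Sigma,h_0)$} if it satisfies \eqref{class} and $X_h$ is affine maximal.

A \emph{chart} is a bounded convex open set $V\subset\bbr^2$ such that a neighbourhood of $\overline V$ is identified with an open subset of $\tS$ by $N=(q,-1)/\sqrt{1+|q|^2}$, after a rotation of $\bbr^3$. In a chart we associate with $h$ the functions
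\be\label{leg}
g(q)=\sqrt{1+|q|^2}\,h,\qquad u(x)=\max_{q\in\overline V}\,(x\cdot q-g(q)),\quad x\in\bbr^2 .
\ee
Where $r[h]>0$, the surface $X_h$ is the graph of $u$, with $x=Dg(q)$. A continuous $h$ is \emph{locally convex} if $g$ is convex in every chart. Equivalently, $h''+h\ge0$ as a measure along every unit speed geodesic. For such $h$, let $\partial h(p)$ be the set of $X\in\bbr^3$ for which $h-X\cdot N$ has a local minimum equal to $0$ at $p$. It is a nonempty compact convex set, and in a chart it projects bijectively onto the subdifferential $\partial g(p)$.

\vskip0.1in
\noindent\textbf{2.3. The second variation}
\vskip0.05in

Consider a compactly supported variation of an affine maximal surface, with component $f$ along the affine normal. Calabi's formula \cite{Ca} (see also \cite[Chapter 5]{LSZH}) for the second variation is
\be\label{second}
\mathcal A''=-\tfrac3{16}\int\Big(|\hat\nabla^2_0f-A_{\nabla f}|^2+|\hat\nabla^2_0f+A_{\nabla f}+2fB|^2\Big)\,dV .
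\ee
Here $\hat\nabla_0^2$ is the trace-free Hessian of the Blaschke metric, $A$ is the Fubini-Pick tensor and $B$ is the affine shape operator.

\begin{lem}\label{ift}
Let $h$ be a solution for $(\Sigma,h_0)$. For all data smoothly close to $(\Sigma,h_0)$ there is exactly one solution $C^{4,1/2}$-close to $h$, and it depends smoothly on the data.
\end{lem}

\textbf{Proof.} The linearized Euler-Lagrange operator of $\mathcal A$ is formally self-adjoint. Its principal part is a nonzero multiple of the square of a second order elliptic operator, so its Dirichlet problem is Fredholm of index zero \cite{ADN}. An element of the kernel gives a smooth $f$ with $f=0$, $df=0$ on $\partial\Sigma$ and $\mathcal A''=0$. Formula \eqref{second} extends to such $f$ by density in $W^{2,2}_0$, so $\hat\nabla_0^2f=A_{\nabla f}$. In a conformal coordinate, $\psi=f_{\bar z}$ therefore satisfies $|\psi_{\bar z}|\le C|\psi|$, and so does its extension by zero across $\partial\Sigma$. By Carleman's unique continuation theorem (see \cite{Ve}), $\psi=0$, and thus $f=0$. The implicit function theorem and elliptic regularity finish the proof. \hfill$\Box$

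\section{A Bernstein theorem on the half-plane}

We begin with the interior estimate. It is due to Trudinger-Wang \cite{TW1}, and is the estimate from which they derived Chern's conjecture. We include a short different proof, which introduces the method. The factor used in it to remove two changes of sign goes back to Robertson \cite{Ro}.

\begin{lem}\label{int}
Let $u$ be a convex function which solves \eqref{eq} on the bounded set $S=\{u<1\}$, with $u(0)=0$, $Du(0)=0$, $D^2u(0)=I$. There are absolute constants such that $B_c\subset S\subset B_C$ and
$$\tfrac12I\le D^2u\le2I,\qquad |D^mu|\le C_m\quad(m\geq3)\qquad\text{in }B_c .$$
In particular $\{u<c^2/4\}\subset B_c$.
\end{lem}

\textbf{Proof.} Map $\{u\le\frac12\}$ conformally onto the closed unit disc, with coordinate $z=s+it$, so that $x=0$ and $dx=R(ds,dt)$ at $z=0$, where $R>0$. Choose $f_0(0)=i$ and $f_1(0)=f_2(0)=0$. Then $|f_1'(0)|=|f_2'(0)|=R$.

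The curve $\{u=\frac12\}$ is strictly convex. So for $j=1,2$ the function $\nu_j=\rho u_j$ changes sign on the unit circle at exactly two points $a,b$. The function $(z-a)(z-b)/(z\sqrt{ab})$ is real on the circle and changes sign at the same points. For one choice of the square root,
$$F=f_j\,\frac{(z-a)(z-b)}{z\sqrt{ab}}$$
is therefore holomorphic with $\im F\ge0$ and $|F(0)|=R$. Lemma \ref{hardy}(i) with $p=\frac34$ and H\"older's inequality give $\|f_j\|_{1/4}\le CR$.

By \eqref{lel} and \eqref{hol}, $u=\im\int_0^zf_1\,df_2-\re f_1\,\im f_2$. Since $u=\frac12$ on the circle, Lemma \ref{hardy}(ii) yields $1\le CR^2$.

On $|z|\le\frac12$ the harmonic functions $\rho$, $\nu_1/R$, $\nu_2/R$ have bounded derivatives of every order, and $\rho\ge\frac13$ by Harnack's inequality. By \eqref{lel}, the maps $z\mapsto x/R$ and $z\mapsto Du/R$ also have bounded derivatives there, and both have differential $I$ at $0$. The inverse function theorem gives $\frac12I\le D^2u\le2I$ and $|D^mu|\le C_mR^{2-m}$ on a disc $B_{cR}\subset S$. Hence $R\le C$, and $S\subset B_C$ by convexity. \hfill$\Box$

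\vskip0.1in
\textbf{Proof of Theorem \ref{T3}.} We use the notation of 2.1 for $v$. By convexity, $v\ge\frac12x_1^2$, and $v_2>0$ for $x_2>0$.

\textbf{Step 1. Nodal curves.} Fix $a\in\bbr$. For each $x_2\geq0$ the function $v_1(\cdot,x_2)$ is an increasing diffeomorphism of $\bbr$. So $\{v_1=a\}$ is a single curve, parametrized by $x_2\ge0$ and starting at $(a,0)$. Let $f$ be the holomorphic function with
$$\im f=G:=\nu_1-a\nu_0=\rho\,(v_1-a),\qquad f(a,0)=0 .$$
Along the curve, $d\re f=-{*dG}=-\rho^{-1}dx_2$, so $f<0$ on it except at $(a,0)$. Away from that point, $f$ therefore omits $[0,\infty)$, and it has an argument with
\be\label{arg}
0<\arg f<\pi\ \text{ where }v_1>a,\qquad \pi<\arg f<2\pi\ \text{ where }v_1<a .
\ee

\textbf{Step 2. The conformal type.} The double of the half-plane is simply connected and noncompact. By uniformization, the closed half-plane is conformal to the closed unit disc minus a closed arc $E$ of the circle, possibly a single point. As we approach $E$ we have $|x|\to\infty$.

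Take for $f_1$ the function $f$ of Step 1 with $a=0$. Then $f_0$, $\sqrt{f_1}$ and $f_2$ have positive imaginary parts, so $f_0,f_1,f_2\in H^{1/4}$. By \eqref{lel}, \eqref{hol} and Lemma \ref{hardy}(ii), $x_1$ and $x_2$ have finite radial limits almost everywhere. Hence $E$ is a point.

We may thus use a conformal coordinate $z=s+it$ ranging over $\{t\ge0\}$. The positive harmonic function $\nu_2$ vanishes on $\{t=0\}$, so after a dilation $\nu_2=t$. On $\{t=0\}$ we have $v_1=x_1$ and $x_2=0$, and \eqref{lel} gives
\be\label{bc}
\partial_sx_1=\rho,\qquad \nu_1=\rho x_1,\qquad \partial_t\nu_1=x_1\rho_t .
\ee

\textbf{Step 3. The sign of $\rho_t$.} Take any boundary point $(a,0)$, and translate $s$ so that it is $z=0$. Let $f,G$ be as in Step 1, and put
$$\xi(s)=x_1(s,0)-a,\qquad Q(s)=\xi(s)/s,\qquad \rho_0=\rho(0)=Q(0).$$
By \eqref{bc}, $\xi'=\rho$, $G=\xi\xi'$ and $G_t=\xi\rho_t$ on the real axis. Thus $G_{st}(0)=\rho_0\rho_t(0)$.

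The function $F=f/z$ is smooth up to the real axis, and $F(0)=i\rho_0^2$. Its argument is a bounded harmonic function whose boundary values lie in $(0,\pi)$, by \eqref{arg}. So $P=\im F$ is a positive harmonic function. Taking real parts in $f''(0)=2F'(0)$, we get
\be\label{Pt}
2P_t(0)=G_{st}(0)=\rho_0\rho_t(0).
\ee

A positive harmonic function $\phi$, smooth on $\{t\ge0\}$, is the sum of its Poisson integral and a term $\beta_\phi t$ with $\beta_\phi\ge0$. Hence $\int\phi(s)(1+s^2)^{-1}ds<\infty$ and
\be\label{herg}
\pi\phi_t(0)=\pi\beta_\phi+\pv\int_\bbr\frac{\phi(s)-\phi(0)}{s^2}\,ds .
\ee
Since $v_2=t/\rho$ is unbounded, $\beta_\rho=0$. On the real axis
$$\rho=Q+sQ',\qquad 2P=2Q^2+s(Q^2)' .$$
We insert these in \eqref{herg} and integrate by parts. The terms at infinity vanish, because the integrability of $\rho/(1+s^2)$ and $P/(1+s^2)$ gives $\xi=o(s^2)$ and $\xi^2=o(|s|^3)$. The result is
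$$\pi\rho_t(0)=2\pv\int_\bbr\frac{Q-\rho_0}{s^2}\,ds,\qquad
2\pi P_t(0)=2\pi\beta_P+3\pv\int_\bbr\frac{Q^2-\rho_0^2}{s^2}\,ds .$$
Now write $Q^2-\rho_0^2=(Q-\rho_0)^2+2\rho_0(Q-\rho_0)$ and use \eqref{Pt}. This gives
\be\label{key}
-2\pi\rho_0\rho_t(0)=2\pi\beta_P+3\int_\bbr\frac{(Q-\rho_0)^2}{s^2}\,ds\ \ge0 .
\ee

\textbf{Step 4. Conclusion.} The boundary point was arbitrary, so $\rho_t\le0$ on the whole real axis. The even extension of $\rho$ is then a positive superharmonic function on the plane, and hence constant. By \eqref{key}, $\beta_P=0$, so $P\equiv\rho_0^2$ and $f=i\rho_0^2z$. Thus $v_1$ and $v_2$ are affine functions of $(s,t)$, and by \eqref{lel} so are $x_1$ and $x_2$. Therefore $v$ is quadratic. \hfill$\Box$

\section{Limits of affine maximal surfaces}

In this section and the next we prove the following compactness theorem.

\begin{thm}\label{cpt}
Suppose that $N|_\Sigma$ covers no hemisphere. Let the domains $\Sigma_k\subset\tS$ converge smoothly to $\Sigma$, let $h_0^{(k)}\to h_0$ smoothly on $\tS$, and let $h^{(k)}$ be a solution for $(\Sigma_k,h_0^{(k)})$. Then, along a subsequence, $h^{(k)}$ is bounded in $C^m(\bS_k)$ for every $m$, and $r[h^{(k)}]\ge cI$ with $c>0$.
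\end{thm}

We extend $h^{(k)}$ by $h_0^{(k)}$ outside $\Sigma_k$. After shrinking $\tS$, these extensions are of class $C^1$ and locally strictly convex for large $k$. We pass to subsequences without comment.

\begin{lem}\label{c0}
The functions $h^{(k)}$ converge locally uniformly to a locally convex function $h$ which equals $h_0$ outside $\Sigma$.
\end{lem}

\textbf{Proof.} A bounded family of locally convex functions is locally equi-Lipschitz, so it suffices to bound $\sup_{\Sigma_k}|h^{(k)}|$. Otherwise we divide by this supremum and obtain in the limit a locally convex $\hat h\not\equiv0$ which vanishes outside $\Sigma$. Let $m\ge0$ be its maximum. Along a geodesic from a maximum point, $\hat h'(0)=0$ and $\hat h''+\hat h\ge0$, so $\hat h\ge m\cos t$ for $t\le\pi$. If $m=0$, the zero set of $\hat h$ is open and closed, which is impossible. If $m>0$, all these geodesics stay in $\Sigma$ for $t<\pi/2$. Then $N|_\Sigma$ covers a hemisphere, a contradiction. \hfill$\Box$

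For $p\in\bS$ and $X\in\partial h(p)$, let $C(p,X)$ be the component of $\{q\in\tS:X\in\partial h(q)\}$ containing $p$. It is the set of normals of the limit surface at $X$.

\begin{lem}\label{chart}
The set $C(p,X)$ is compact. There is a chart $V\supset C(p,X)$ in which $C(p,X)=\partial u(x)$, where $u$ is given by \eqref{leg} and $X=(x,u(x))$.
\end{lem}

\textbf{Proof.} We first show that $h''+h$ does not vanish identically along any geodesic of length $\pi$. Suppose that it does, and let $p_0$ be the initial point. Let $E$ be the set of unit vectors at $p_0$ which generate such geodesics. These geodesics lie in $\bS$, since $r[h_0]>0$, so $E$ is closed. A geodesic $\gamma$ from $p_0$ close to one of them has the same endpoint, because $N(\gamma(\pi))=-N(p_0)$ and $N$ is locally injective. Since
$$\int_0^\pi(h''+h)\sin t=h(\gamma(0))+h(\gamma(\pi)),$$
the set $E$ is also open, and so it is the whole circle. The geodesics from $p_0$ then define a continuous section $S^2\to\bS$ of $N$. Its image is open and closed in $\tS$, which is absurd.

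The set $\{q:X\in\partial h(q)\}$ is closed, meets each chart in a convex set, and has only isolated points outside $\bS$. So $C=C(p,X)$ is a compact subset of $\bS$. Any two of its points are joined by a shortest path in $C$, which is a geodesic by local convexity, as in the Tietze-Nakajima theorem. Along this geodesic $h=X\cdot N$, so its length is less than $\pi$. Hence $N$ is injective on $C$, and $N(C)$ is a compact spherically convex set without antipodal points. Such a set lies in an open hemisphere. Moreover $N$ is injective on a neighbourhood of $C$, so a small convex neighbourhood $V$ of $C$ is a chart. Finally $\partial u(x)=\{q\in\overline V:X\in\partial h(q)\}$ is convex and contains $C$, so it equals $C$. \hfill$\Box$

We call this a \emph{chart at $(p,X)$}. In it we use \eqref{leg} to define $g,g_0,g^{(k)},g_0^{(k)}$ and $u,u^{(k)}$. The functions $u^{(k)}$ are convex and $C^1$ on $\bbr^2$, converge uniformly to $u$, and solve \eqref{eq} on the uniformly bounded sets $\{Du^{(k)}\in V\cap\Sigma_k\}$. On $Dg_0^{(k)}(V\setminus\Sigma_k)$, the function $u^{(k)}$ agrees with the Legendre transform $\varphi^{(k)}$ of $g^{(k)}_0$. Put $\Gamma_k=Dg_0^{(k)}(V\cap\partial\Sigma_k)$.

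Given $\zeta\in\Gamma_k$, we translate $\zeta$ to $0$, subtract $\ell_\zeta$, and change $x$ linearly so that
\be\label{norm}
\begin{gathered}
\varphi^{(k)}=\tfrac12|x|^2+O(|x|^3),\qquad \Gamma_k=\{x_2=\gamma(x_1)\},\quad\gamma=O(x_1^2),\\
u^{(k)}=\varphi^{(k)}\quad\text{for }x_2\le\gamma(x_1)
\end{gathered}
\ee
near $0$. We call these the \emph{coordinates at $\zeta$}. The changes of coordinates and the constants in \eqref{norm} are bounded, uniformly in $k$ and locally uniformly in $\zeta$.

The next lemma excludes corners, with a rate. The function $wK^3$ in its proof is modelled on \cite[Lemma 4.2]{TW2}. The additional point is to compare it with $u$ itself.

\begin{lem}\label{power}
Let $u\in C^1(\bbr^2)$ be convex, with $u\ge u(0)=0$ and $u(0,t)=O(t^2)$. Let $y=(0,\sigma)$, and suppose that for some $\Lambda\geq1$:
\begin{itemize}
\item[(i)] $\Lambda^{-1}\le\sigma\le\Lambda$ and $u(y)\le\Lambda$;
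\item[(ii)] the set $\{x:\ell_x(y)>0\}$ lies in $B_\Lambda$, and $u$ solves \eqref{eq} on it;
\item[(iii)] for $|a|\le\Lambda^{-1}$ there is $\gamma(a)$ with $|\gamma(a)|\le\Lambda a^2$ and $u(a,\gamma(a))\le\Lambda a^2$.
\end{itemize}
Then $u(0,t)\le Ct^{10/9}$ for $0\le t\le\sigma$, where $C$ depends only on $\Lambda$.
\end{lem}

\textbf{Proof.} For $\delta>0$ put $K(x)=\ell_x(y)-\delta$. Then $K\le\Lambda$, and $\{K\ge0\}$ is a compact subset of the open set in (ii). Write $L=u^{ij}\partial_{ij}$, and let $\langle\,,\rangle$ be the inner product $u^{ij}$ on covectors. We have $K_i=u_{ij}(y_j-x_j)$, and therefore
$$LK=-\tfrac43\langle d\log w,dK\rangle-2,\qquad L\log w=-|d\log w|^2 .$$
Let $J>0$ be smooth, and put $\alpha=d\log K$, $\beta=d\log J$. At a positive maximum of $wK^3/J$ on $\{K\geq0\}$ we have $d\log w=\beta-3\alpha$ and
$$0\ge-|\beta-3\alpha|^2-4\langle\beta-3\alpha,\alpha\rangle-\frac6K-3|\alpha|^2-\frac{LJ}J+|\beta|^2
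=2\langle\alpha,\beta\rangle-\frac6K-\frac{LJ}J .$$
That is,
\be\label{mp}
2DJ\cdot(y-x)\le6J+K\,LJ .
\ee

First take $J=2\Lambda^2-|x|^2$. Then $LJ\le-4w^{2/3}$, so $Kw^{2/3}\le C$ at the maximum point. Hence $wK^3\le C$ on $\{K>0\}$. Next take $J=u+\epsilon$. Then $LJ=2$ and $DJ\cdot(y-x)=K+\delta-u$, so \eqref{mp} gives $J\ge\delta/4$ at the maximum point. Combining the two and letting $\epsilon\to0$, we obtain
\be\label{wK}
wK^3\le Cu/\delta\qquad\text{on }\{K>0\}.
\ee

Let $t$ maximize $t^{-10/9}u(0,t)$ on $(0,\sigma]$, and write $u(0,t)=m=pt$. We may assume that $m>0$ and that $t$ is small in terms of $\Lambda$. We have $p\le\Lambda^2$ and $u(0,8t)\le11m$. Choose $a=c\sqrt m$ with $c$ so small that $|\gamma(\pm a)|\le t/10$ and $\Lambda a^2\le m$. The triangle with vertices $(\pm a,\gamma(\pm a))$ and $(0,8t)$ contains the rectangle $\{|x_1|\le a/3,\ t/2\le x_2\le4t\}$, so $0\le u\le11m$ there. By convexity,
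$$|u_1|\le C\sqrt m,\qquad |u_2|\le Cp\qquad\text{for }|x_1|\le a/6,\ t\le x_2\le3t .$$
Since $u(0,2t)-u(0,t)\ge m$, it follows that $u_2\ge p/2$ on a rectangle
$$Z=\{|x_1|\le c'\sqrt m,\ 2t\le x_2\le3t\}.$$
On $Z$ we thus have $\ell_x(y)\ge\sigma p/2-Cpt\ge\sigma p/3$. Taking $\delta=\sigma p/6$ in \eqref{wK} gives $w\le Ct/p^3$, that is, $\det D^2u\ge cp^4t^{-4/3}$ on $Z$. Consequently
$$cp^4t^{-4/3}\cdot t\sqrt m\le|Du(Z)|\le Cp\sqrt m,$$
and so $p\le Ct^{1/9}$. \hfill$\Box$

\begin{prop}\label{limit}
For $p\in\bS$ and $X\in\partial h(p)$, the sets $\partial h(p)$ and $C(p,X)$ are single points. In $\Sigma$ the function $h$ is smooth with $r[h]>0$, and $h^{(k)}\to h$ in $C^\infty_{\rm loc}(\Sigma)$.
\end{prop}

\textbf{Proof. Step 1.} Let $X=(x,u(x))$ be an exposed point of $\partial h(p)$, or its only point, and use a chart at $(p,X)$. \emph{We claim that if $x\notin Dg_0(\overline V\setminus\Sigma)$, then near $x$ the function $u$ is smooth, $D^2u>0$, and $u^{(k)}\to u$ smoothly.}

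Since $\partial u(x)\subset V$, there is a disc $B$ about $x$ with $Du^{(k)}(B)\subset V\cap\Sigma_k$ for large $k$. So $u^{(k)}$ solves \eqref{eq} in $B$. After subtracting an affine function, $u\ge0$, $u$ grows at least linearly, and $F=\{u=0\}$ is the projection of $\partial h(p)$. Choose an affine function $l$ with $l(x)=1=\max_Fl$ and $F\cap\{l\ge0\}\subset B$. As $\sigma\downarrow0$, the sets $\{u\le\sigma l\}$ decrease to $F\cap\{l\ge0\}$. For small $\sigma$ they are therefore compact in $B$, and
$$\min(u-\sigma l)=-\sigma(1+o(1)),\qquad (u-\sigma l)(x)=-\sigma .$$
Fix a small $\sigma$. We apply Lemma \ref{int}, after normalization, to $u^{(k)}-\sigma l$ on $\{u^{(k)}<\sigma l\}$. The normalizations stay bounded because these sets converge, and a fixed neighbourhood of $x$ lies in the part where the lemma gives estimates. This proves the claim.

\textbf{Step 2.} Let $p\in\partial\Sigma$. By continuity from outside, $X_0(p)\in\partial h(p)$. Suppose that $\partial h(p)$ is not a point. Then it has an exposed point $X\ne X_0(p)$. If $x=Dg_0(q)$ with $q\in\overline V\setminus\Sigma$, then $p,q\in\partial u(x)$, so
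$$g_0(p)-g_0(q)=Dg_0(q)\cdot(p-q).$$
As $g_0$ is strictly convex, $p=q$ and $X=X_0(p)$, which is false. So Step 1 applies, and contradicts the fact that $u$ is affine on a segment ending at $x$. Hence $\partial h(p)=\{X_0(p)\}$.

\textbf{Step 3.} Let $p\in\partial\Sigma$. Take a chart at $(p,X_0(p))$, and coordinates at points of $\Gamma_k$ which tend to $Dg_0(p)$. We check the hypotheses of Lemma \ref{power} for $u^{(k)}$. Conditions (i) and (iii) are clear. With $q=Du^{(k)}(x)$,
$$\ell_x(0,\sigma)=\sigma q_2-g^{(k)}(q).$$
On $\partial V$ we have $g^{(k)}\ge c>0$, because $\{g=0\}=\partial u(0)\subset V$. On $V\setminus\Sigma_k$ we have $g^{(k)}\ge c|q|^2$, and $q_2\le C|q|^2$ by \eqref{norm}. So for a small fixed $\sigma$, the inequality $\ell_x(0,\sigma)>0$ forces $q\in V\cap\Sigma_k$. This is (ii). In the limit we obtain $u(0,t)\le Ct^{10/9}$ for small $t>0$. Together with \eqref{norm} this gives $\partial u(0)=\{0\}$. Thus $C(p,X_0(p))=\{p\}$.

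\textbf{Step 4.} Let $p\in\Sigma$, and let $X$ be as in Step 1. If $x=Dg_0(q)$ with $q\in\overline V\setminus\Sigma$, then $q\in C(p,X)\subset\bS$ and $X=X_0(q)$. So $q\in\partial\Sigma$ and $p\in C(q,X_0(q))$, contrary to Step 3. Hence Step 1 applies, and the Legendre transform gives all the assertions near $p$. \hfill$\Box$

\section{Estimates up to the boundary}

Fix $p\in\partial\Sigma$ and a chart at $(p,X_0(p))$, translated so that $Dg_0(p)=0$. By Proposition \ref{limit}, there is $r>0$ such that the limit of the $u^{(k)}$ is $C^1$ and strictly convex near $\overline B_{3r}$. For large $k$, the arc $\Gamma_k$ divides $B_{3r}$ into a part where $u^{(k)}=\varphi^{(k)}$ and a part $\Omega_k$ where $u^{(k)}$ solves \eqref{eq} and is smooth up to $\Gamma_k$.

We now drop the index $k$, so that $u$ stands for $u^{(k)}$, and use the coordinates at a point $\zeta\in\Gamma\cap B_{2r}$. All estimates and limits below are uniform in $\zeta$ and in large $k$. Put
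$$S_H=\{u<H\},\qquad b(H)=\sup_{S_H}x_2 .$$
The function $b$ is concave and increasing, with $b(0+)=0$. Strict convexity and differentiability of the limit imply that, as $H\to0$,
\be\label{small}
\operatorname{diam}S_H\to0,\qquad \sup_{S_H}|Du|\to0,\qquad H/b(H)\to0 .
\ee
By \eqref{norm}, the tangent plane at $(a,\gamma(a))$ is
\be\label{tan}
\ell_{(a,\gamma(a))}(x)=ax_1-\tfrac12a^2+O\big(a^2(|a|+|x|)\big).
\ee
Taking $a=x_1$ gives $u\ge x_1^2/4$ near $0$. We claim that for $H\le H_0$, with $H_0$ small,
\be\label{shape}
\{|x_1|\le c_0\sqrt H,\ -c_0\sqrt H\le x_2\le c_0b(H)\}\subset S_H\subset\{|x_1|\le2\sqrt H\},
\ee
where $c_0=\frac1{20}$. Indeed, $S_H$ contains the rectangle $\{|x_1|\le\frac12\sqrt H,\ -\frac12\sqrt H\le x_2\le-CH\}$, on which $u=\varphi$. Its convex hull with the top point of $\overline S_H$ contains the left side of \eqref{shape}, because $H=o(b(H))$.

\begin{lem}\label{growth}
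There are $\epsilon\in(0,\frac12]$ and $c,C>0$ such that
\be\label{pow}
c\,(H'/H)^{9/10}\le b(H')/b(H)\le(H'/H)^{\epsilon}\qquad\text{for }0<H'\le H\le H_0,
\ee
\be\label{eng}
u(x)\le-C\ell_x(0)\qquad\text{for }x\in\overline\Omega\cap S_{H_0}.
\ee
\end{lem}

\textbf{Proof.} We start with the upper bound. At the top point $\bar x$ of $\overline S_H$ we have $Du(\bar x)=(0,\tau)$, where $\tau>0$ is small and $1/\tau=b'(H)$ for almost every $H$. The minimum of $u-\tau x_2$ is $-\chi$, where $\chi=\tau b(H)-H>0$. The convex set $T=\{u<\tau x_2\}$ is small and contains $\bar x\in\Omega$. It does not meet $\Gamma$, where $u\ge x_1^2/4\ge\tau x_2$. So $T\subset\Omega$ and $0\in\partial T$. Lemma \ref{int} on $T$ shows that $u-\tau x_2+\chi\le C\chi s^2$ at the point $(1-s)\bar x$, for $0\le s\le1$. Since $u\ge0$, this yields
$$s\tau b(H)-H\le Cs^2\tau b(H).$$
For $s=1/(2C)$ we get $Hb'(H)\ge b(H)/(4C)$. Integration gives the upper bound in \eqref{pow}.

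For the lower bound, fix $\lambda>0$ so small that $8\lambda\le c_0^2$ and $4\lambda^{1/20}\le c_0$. Call $H\le H_0$ \emph{good} if $b(\lambda H)\ge\lambda^{19/20}b(H)$. Let $H$ be good, let $x\in\overline\Omega\cap\partial S_H$, and let $y=(0,s)$ with $0\le s\le\lambda b(H)$. The point $x'=(1-\lambda)y+\lambda x$ satisfies
$$|x_1'|\le2\lambda\sqrt H,\qquad -C\lambda H\le x_2'\le2\lambda b(H)\le4\lambda^{1/20}b(\lambda H/2).$$
By \eqref{shape}, $x'\in S_{\lambda H/2}$. Since $u(x')\ge\ell_x(x')=(1-\lambda)\ell_x(y)+\lambda H$, we conclude that
\be\label{vis}
\ell_x(y)\le-\lambda H/2 .
\ee

Take $s=\lambda b(H)$. The set $\{x:\ell_x(y)>0\}$ is star-shaped about $y\in\Omega\cap S_H$, by the convexity of $u$. By \eqref{vis} and \eqref{tan} it does not meet $\partial(\Omega\cap S_H)$, so it lies in $\Omega\cap S_H$. Hence Lemma \ref{power} applies to $H^{-1}u(\sqrt Hx_1,b(H)x_2)$, with $\sigma=\lambda$ and a uniform $\Lambda$. It gives
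\be\label{low}
b(H')\ge c\,(H'/H)^{9/10}\,b(H)\qquad\text{for all }H'\le H .
\ee
This also holds for $H=H_0$. In that case $\ell_x(0)\le-c$ on $\partial S_{H_0}$ by strict convexity, and the same argument works with a small fixed $s$.

Suppose that \eqref{low} holds for $H$ and that none of $\lambda H,\ldots,\lambda^jH$ is good. Then $c\lambda^{9(j+1)/10}\le\lambda^{19j/20}$, which bounds $j$. Starting from $H_0$, we thus find heights tending to $0$, with bounded successive ratios, for which \eqref{low} holds with one constant. As $b$ is increasing, \eqref{low} holds for every $H\le H_0$ with a smaller constant. This proves \eqref{pow}.

By \eqref{pow}, every $H\le H_0$ is good for a suitable smaller $\lambda$. Then \eqref{vis} with $s=0$ and $H=u(x)$ is \eqref{eng}. \hfill$\Box$

Let $\Theta=(u^{ia}u^{jb}u^{lc}u_{ijl}u_{abc})^{1/2}$. This quantity is invariant under affine changes of $x$, and it is multiplied by $\sqrt H$ when $u$ is divided by $H$. We shall use two consequences of a bound on $\Theta$.
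\begin{itemize}
\item[(a)] Along a segment with unit direction $e$ we have $|\partial_e\log u_{ff}|\le\Theta\sqrt{u_{ee}}$ for every vector $f\neq0$. Moreover $\int\sqrt{u_{ee}}$ is bounded in terms of the length and of $\sup|Du|$. So bounds on $\Theta$ and $Du$ make the Hessians at the two ends comparable.
\item[(b)] Suppose that $\Theta\le C$ and $cI\le D^2u\le CI$. Then \eqref{eq} states that $u^{ij}u^{ab}u_{ijab}$ equals a bounded function, quadratic in $D^3u$, and the coefficients are Lipschitz. If the boundary and the Dirichlet data $u,Du$ on it have smooth bounds, the $L^p$ and Schauder estimates of \cite{ADN} bound all derivatives of $u$, locally up to the boundary.
\end{itemize}

\textbf{Proof of Theorem \ref{cpt}.} It suffices to bound $\Theta$ on $\overline\Omega_k\cap B_{r/2}$ independently of $k$. Indeed, by (a) the Hessians near $0$ are then comparable to the Hessians at a fixed interior point, where Proposition \ref{limit} applies. By (b) and the Legendre transform we get the required estimates near $p$, and finitely many such neighbourhoods cover $\partial\Sigma$.

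Suppose that there is no such bound. Let $x^{(k)}$ maximize $(r-|x|)^{1/(2\epsilon)}\Theta$ on $\overline\Omega_k\cap\overline B_r$, and put $H_k=\Theta(x^{(k)})^{-2}$. The maxima tend to infinity, so
\be\label{pick}
H_k\to0,\qquad H_k^{\epsilon}=o(r-|x^{(k)}|).
\ee
By Lemma \ref{int}, for a large absolute constant $C_1$ the set $\{u-\ell_{x^{(k)}}<C_1H_k\}$ is not contained in $\Omega_k$. Its diameter tends to zero, so it contains a point $\zeta_k\in\Gamma_k\cap B_{2r}$. In the coordinates at $\zeta_k$ we have $-\ell_{x^{(k)}}(0)<C_1H_k$, and \eqref{eng} gives $x^{(k)}\in S_{CH_k}$. Define
$$v^{(k)}(x)=H_k^{-1}u^{(k)}\big(\sqrt{H_k}\,x_1,\ b(H_k)\,x_2\big).$$
By \eqref{shape} and \eqref{pow}, the rescaled points $x^{(k)}$ stay bounded, and $\Theta=1$ at them. By \eqref{pow} and \eqref{pick}, $\Theta\le2$ on any bounded part of the rescaled $\overline\Omega_k$ once $k$ is large.

The rescaled boundary is $x_2=\gamma(\sqrt{H_k}x_1)/b(H_k)$. It converges smoothly to $\{x_2=0\}$, since $H_k/b(H_k)\to0$. Along $\Gamma_k$ we have $u_2=O(x_1^2)$, and $b(H_k)\to0$. Hence the boundary values of $v^{(k)}$ and $Dv^{(k)}$ converge smoothly to $\frac12x_1^2$ and $(x_1,0)$.

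By \eqref{shape} and the upper bound in \eqref{pow}, the $v^{(k)}$ are locally bounded. Their derivatives in the directions $(\pm1,1)$ increase along lines issuing from the boundary, so the gradients are locally bounded up to the boundary as well. By (a), on each bounded set $D^2v^{(k)}$ is comparable to $A_k=D^2v^{(k)}(0,1)$, and the gradient bound shows that $A_k$ is bounded. Let $v$ be a limit of the $v^{(k)}$. Then $v\ge x_1^2/4$ and $v(0,2)\ge1$.

If $\lim A_k$ had a null vector, $v$ would be affine in that direction. The inequality $v\ge x_1^2/4$ would force the direction to be $(0,1)$. The boundary conditions would then give $v=\frac12x_1^2$, which is impossible. So (b) applies, and $v^{(k)}\to v$ smoothly up to the boundary, with $D^2v>0$.

The lower bound in \eqref{pow} gives $v(0,t)\ge ct^{10/9}$ for large $t$, so $v_2$ is unbounded. By Theorem \ref{T3}, $v$ is quadratic. But $\Theta=1$ at one point. This contradiction completes the proof. \hfill$\Box$

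\section{The affine Plateau problem}

Both proofs below use a family of shrinking domains. Choose a Morse function on $\bS$ which is constant and maximal on $\partial\Sigma$, and has no critical points there and no interior local maxima. Its downward gradient flow carries $\Sigma$ to a decreasing family of smooth domains $\Sigma_\tau$, $\tau\ge0$. The intersection $\Sigma_\infty$ of their closures is a compact set consisting of finitely many points and curves. In particular, the area of $\Sigma_\tau$ tends to zero.

\vskip0.1in
\textbf{Proof of Theorem \ref{T1}.} Suppose first that a solution exists, and that $N$ maps an open set $O\subset\Sigma$ diffeomorphically onto the open hemisphere with centre $e$. The harmonic function $\kappa^{-1/4}N\cdot e$ is positive in $O$ and zero on $\partial O$, contrary to the maximum principle. So the condition is necessary.

Now consider a smooth path of data $(N,h_0)$ on $M$ along which no hemisphere is covered. A small change of $N$ is the same, after reparametrization, as a small change of the domain $\Sigma\subset\tS$. By Theorem \ref{cpt} and Lemma \ref{ift}, the solutions form a finite covering of the parameter interval. Hence their number is constant.

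We deform the given data in four stages.
\begin{enumerate}
\item Join $h_0$ linearly to the constant $1$.
\item Choose a closed disc in $S^2$ disjoint from $N(\Sigma_\infty)$, and a smooth path of M\"obius transformations $m_s$, $0\le s\le1$, such that $m_0$ is the identity and $m_1$ maps the complement of the disc into the open lower hemisphere. Shrink $\Sigma$ to $\Sigma_\tau$, with $\tau$ so large that $N(\bS_\tau)$ misses the disc and each $m_s\circ N|_{\Sigma_\tau}$ has area less than $2\pi$, counted with multiplicity.
\item Deform $N$ to $m_1\circ N$, keeping $h_0=1$.
\item Join $h_0$ linearly to the support function of the paraboloid $u=\frac12|x|^2$.
\end{enumerate}
No hemisphere is covered at any stage. The final data have the paraboloid as a solution, so it remains to show that they have no other.

For these data, $q$ is a globally defined immersion of $M$ into $\bbr^2$. For any solution, $x=Dg$ is another such immersion with the same orientation, and $x=q$ on $\partial M$. Use $x$ as local coordinates and put $D=\det D^2u$. Stokes' theorem gives $\int D\,dx=\int dq=\int dx$. Therefore, by Jensen's inequality,
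\be\label{jen}
\int D^{1/4}dx\le\int dx\le\int D^{-1/4}dx .
\ee
The function $\eta=u-\frac12|x|^2$ and its gradient vanish on $\partial M$. Integrating \eqref{eq} against $\eta$, and using $\operatorname{tr}(u^{ij})\ge2D^{-1/2}$, we find
$$0=\int wU^{ij}\eta_{ij}\,dx=\int D^{1/4}\big(2-\operatorname{tr}(u^{ij})\big)dx\le2\int\big(D^{1/4}-D^{-1/4}\big)dx .$$
So equality holds here and in \eqref{jen}. This forces $D^2u=I$, and thus $\eta=0$.

Hence the original data have exactly one solution. It depends smoothly on the data by Lemma \ref{ift}. \hfill$\Box$

\vskip0.1in
\textbf{Proof of Theorem \ref{T2}.} We use the Weierstrass excess function. Let $\bar h$ satisfy \eqref{class}. By Theorem \ref{T1}, no hemisphere is covered. So for each $\tau$ there is a unique solution $h_\tau$ for $(\Sigma_\tau,\bar h)$, and it is smooth in $\tau$. For $\tau=0$ it is the support function $h_0$ of $X_0$. Put
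$$W(\tau)=\mathcal A(h_\tau,\Sigma_\tau)-\mathcal A(\bar h,\Sigma_\tau),\qquad F(r)=(\det r)^{3/4},$$
and write $r=r[h_\tau]$, $\bar r=r[\bar h]$, $F^{ij}=\partial F/\partial r_{ij}$. Let $n$ be the outer unit normal of $\partial\Sigma_\tau$, and let $\mathsf v\le0$ be its normal velocity.

The difference $h_\tau-\bar h$ and its gradient vanish on $\partial\Sigma_\tau$. So there is a function $a$ on $\partial\Sigma_\tau$ with
$$r-\bar r=a\,n\otimes n,\qquad \partial_\tau h_\tau=0,\qquad \nabla\partial_\tau h_\tau=-a\,\mathsf v\,n .$$
We differentiate $W$, integrate by parts twice, and use the Euler-Lagrange equation for $h_\tau$. This gives
$$W'(\tau)=\int_{\partial\Sigma_\tau}\big(F(r)-F(\bar r)-a\,F^{ij}(r)n_in_j\big)\,\mathsf v .$$
The determinant is affine in the direction $n\otimes n$, so $F$ is concave in that direction and the bracket is nonnegative. Thus $W'\le0$, and
$$W(0)\ge W(\tau)\ge-\mathcal A(\bar h,\Sigma_\tau)\longrightarrow0\qquad(\tau\to\infty).$$
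So $h_0$ maximizes $\mathcal A$ in the class \eqref{class}. If $W(0)=0$, then $\bar h$ is also a maximizer, hence a solution, and $\bar h=h_0$ by Theorem \ref{T1}. \hfill$\Box$

\vskip0.1in
\textbf{Proof of Corollary \ref{C1}.} The Gauss image of the graph of $\varphi$ is a compact subset of an open hemisphere, so Theorem \ref{T1} applies. The horizontal projection of the resulting surface is an orientation preserving immersion $\overline\Omega\to\bbr^2$ which is the identity on $\partial\Omega$. Its degree is one over $\Omega$ and zero outside $\overline\Omega$, so it is a diffeomorphism onto $\overline\Omega$. The surface is therefore the graph of the required $u$. The graph of any other solution is joined to that of $\varphi$ by linear interpolation, so it lies in the same class, and uniqueness follows. \hfill$\Box$

\begin{rmk}
The solution also maximizes among competitors with corners or flat pieces. Let $\bar h$ be locally convex on $\tS$ and equal to $h_0$ outside $\Sigma$, and define $\mathcal A(\bar h,\Sigma)$ by its second derivatives almost everywhere. Take a slightly larger domain $\Sigma'\supset\bS$. By Lemma \ref{ift} there is a solution for $(\Sigma',h_0)$. Average $\bar h$ smoothly over small rotations and add a small positive constant. This gives smooth functions with $r>0$ which converge smoothly to $h_0$ near $\partial\Sigma'$, and whose second derivatives converge almost everywhere to those of $\bar h$. By Lemma \ref{ift}, Theorem \ref{T2} and Fatou's lemma, $\mathcal A(\bar h,\Sigma')$ is at most the area of the solution for $(\Sigma',h_0)$. Now let $\Sigma'\to\Sigma$.
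\end{rmk}

\end{document}
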